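\documentclass[10pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thmmain}}
\newtheorem*{corB}{Corollary~\ref{corpa}}
\newtheorem*{thmC}{Theorem~\ref{thmconverse}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{pnum}{\begin{enumerate}[topsep=2pt,itemsep=0pt,label={(\roman*)}]}{\end{enumerate}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bord}{\mathsf{Bord}_3}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\sVect}{\mathsf{sVect}}
\newcommand{\lie}{\mathfrak{t}}
\DeclareMathOperator{\coker}{coker}
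\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{center}
\textbf{\Large Non-Semisimple Three-Dimensional Topological\\[2pt] Field Theories Defined on All Bordisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct three-dimensional topological field theories that are not semisimple, although they are defined on all oriented bordisms and take values in ordinary complex vector spaces. They do not extend to the circle, so not every three-dimensional topological field theory comes from modular fusion categories. In the simplest example, the algebra of the sphere is $\C[x]/(x^2)$ and all essential Dehn twists act with infinite order. This example belongs to a one-parameter family in which the invariant of $S^3$ is an arbitrary complex number. In the opposite direction, we prove that in any three-dimensional topological field theory whose algebra of the sphere is semisimple, the fusion algebra is semisimple and Dehn twists have finite order.
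\end{abstract}

\section{Introduction and summary}

A \emph{three-dimensional topological field theory} in the sense of Atiyah \cite{atiyah} is a symmetric monoidal functor
\[ Z:\Bord\longrightarrow\Vect \]
from the category of closed oriented surfaces and oriented bordisms to finite-dimensional complex vector spaces. It determines two commutative Frobenius algebras. The \emph{algebra of local operators} is $Z(S^2)$, with the product given by a sphere $S^3$ with three balls removed. The \emph{fusion algebra} is $Z(S^1\times S^1)$, with the product given by a circle times a pair of pants. Borrowing the terminology used by Reutter in dimension four \cite{reutter}, we call $Z$ \emph{semisimple} if both algebras are semisimple. The Reshetikhin--Turaev theories of anomaly-free modular fusion categories \cite{turaev} are semisimple. By \cite{bdsv}, every theory that extends to the circle, with values in one of the usual bicategories of 2-vector spaces, is a direct sum of these.

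Field theories built from non-semisimple data have so far given up some part of Atiyah's definition. The trace field theory that Schweigert and Woike \cite{swtrace} obtain from the modified trace of a finite tensor category is defined on a two-dimensional bordism category from which the disk with outgoing closed boundary is excluded. In dimension three, the non-semisimple invariants of Hennings \cite{hennings} and Lyubashenko \cite{lyubashenko} vanish on $S^1\times S^2$, which led Kerler to weaken the gluing axiom \cite{kerlerhalf}. Modified traces restore the gluing axiom, but only for admissible bordisms \cite{dggpr}. Juh\'asz \cite{juhasz} found theories that do not extend to the circle, but they are only lax monoidal. Rozansky--Witten theory \cite{rw} has a non-semisimple algebra of local operators, but its state spaces are super vector spaces.

This raises a basic question: is every three-dimensional topological field theory semisimple, and does it come from modular fusion categories? We show that the answer is no. Throughout, $|H|$ denotes the order of a group $H$ if $H$ is finite, and $|H|=0$ otherwise. For $\alpha\in H^1(M;\Z/2)$, we write $\Z_\alpha$ for the integers twisted by the sign character $\alpha$.

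\begin{thmA}
For every $\lambda\in\C$, there is a topological field theory $J^\lambda:\Bord\to\Vect$ with the following properties.
\begin{pnum}
\item Its algebra of local operators is $\C[x]/(x^2)$. In particular, $J^\lambda$ is not semisimple and does not extend to the circle.
\item For every closed connected oriented three-manifold $M$,
\[ J^\lambda(M)=\lambda\,|H_1(M;\Z)|^2+2\sum_{0\neq\alpha\in H^1(M;\Z/2)}|H_1(M;\Z_\alpha)|^2\ . \]
\item The state space of a surface of genus $g$ has dimension $224$ for $g=1$ and $2^{6g+1}$ otherwise. The Dehn twist about any essential simple closed curve acts on it with infinite order.
\end{pnum}
\end{thmA}

To our knowledge, these are the first non-semisimple theories $\Bord\to\Vect$, and the first ones that do not extend to the circle. They also show that two familiar properties of Reshetikhin--Turaev theories are not consequences of Atiyah's axioms. Vafa's theorem on the finite order of Dehn twists \cite{vafa} fails by (iii). Rigidity fails as well: since $J^\lambda(S^3)=\lambda$, the theories $J^\lambda$ form a continuous family of pairwise non-isomorphic theories.

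The construction starts from the idea of Frohman and Nicas \cite{fn} to assign to a surface the cohomology of its Jacobian. Kerler \cite{kerlerhom} identified their theory with the Hennings theory of a non-semisimple Hopf algebra. It violates the gluing axiom along disconnected surfaces, and the defect is measured by zeroth cohomology. We fix a complex torus $T$ with an action of a finite group $G$. To a surface $\Sigma$ with a $G$-bundle $P$, we assign
\[ H^*\big(H^1(\Sigma;T_P)\big)\otimes H^*\big(H^0(\Sigma;T_P)\big)\otimes\C\big[\pi_0H^0(\Sigma;T_P)\big]\ , \]
where $T_P$ is the associated local system. None of the three factors is functorial on its own, but their product is (Proposition~\ref{propequiv}). Summing over $P$ by the orbifold construction of \cite{sworb} gives a theory with values in super vector spaces. For suitable $G$ and $T$, a gauge transformation acts as the parity operator, so that the orbifold construction removes all odd states (Theorem~\ref{thmeven}). The use of a compact torus was suggested by Rozansky--Witten theory with a flat target, but no input from physics enters the proofs.

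This produces a sequence of theories $J_n:\Bord\to\Vect$, $n\ge1$, with $J_1=J^0$. A theorem of Liu \cite{liu} implies that they satisfy an analogue of the conjecture of Andersen, Masbaum and Ueno \cite{amu} on quantum representations:

\begin{corB}
Let $\varphi$ be a mapping class of a closed connected oriented surface whose Nielsen--Thurston decomposition has a pseudo-Anosov piece. Then, for some $n$, the operator $J_n(\varphi)$ has an eigenvalue off the unit circle.
\end{corB}

Finally, we prove that non-semisimplicity is always visible on the sphere. Hence the algebra $\C[x]/(x^2)$ in Theorem~\ref{thmmain} is as small as possible.

\begin{thmC}
For any topological field theory $Z:\Bord\to\Vect$, the algebra of local operators is semisimple if and only if the fusion algebra is semisimple. In this case, there is an integer $N\geq1$ such that the $N$-th power of every Dehn twist acts trivially on every state space.
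\end{thmC}

We do not decide whether every \emph{semisimple} theory extends to the circle. Nor do we decide whether Lyubashenko's mapping class group representations of an arbitrary anomaly-free modular category occur in a theory $\Bord\to\Vect$.

\subparagraph{Conventions.}
Manifolds are smooth, compact and oriented. Cohomology $H^*(K)$ without specified coefficients is complex cohomology, regarded as a super vector space. We identify $\Vect$ with the full subcategory of purely even objects in the category $\sVect$ of finite-dimensional super vector spaces. We write $\Sigma_g$ for the closed connected surface of genus $g$, and we fix an elliptic curve $E$.

\section{Linearizing spans of compact complex groups}

By a \emph{compact complex group} we mean a compact abelian complex Lie group, not necessarily connected. Homomorphisms between such groups are holomorphic. A homomorphism has finite kernel (cokernel) if and only if its differential is injective (surjective).

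A holomorphic map $f$ of compact complex manifolds has a pull-back $f^*$ in cohomology. It also has a push-forward $f_!$, defined by Poincar\'e duality for the complex orientations. Both are even maps. Since all real dimensions are even, both are compatible with products without any signs.

\begin{definition}
To a span $K_0\xleftarrow{s}K\xrightarrow{t}K_1$ of compact complex groups, we associate two linear maps:
\begin{align*}
[K]&:H^*(K_0)\longrightarrow H^*(K_1)\ , & [K]&:=t_!\,s^*\ ,\\
\langle K\rangle&:\C[\pi_0K_0]\longrightarrow\C[\pi_0K_1]\ , & \langle K\rangle(\xi)&:=\frac{|\pi_0K_0|}{|\pi_0K|}\sum_{\kappa\in\pi_0K,\ s(\kappa)=\xi}t(\kappa)\ .
\end{align*}
\end{definition}

Both assignments send identity spans to identities and products of spans to tensor products. To describe their behavior under composition, consider two spans
\[ K_0\xleftarrow{s}K\xrightarrow{t}K_1\xleftarrow{s'}K'\xrightarrow{t'}K_2 \]
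and the homomorphism $\delta:K\times K'\to K_1$, $\delta(a,b)=t(a)-s'(b)$. Its kernel is the fiber product, and hence a span from $K_0$ to $K_2$.

\begin{lemma}\label{lemmapushpull}
\begin{pnum}
\item If $q:\widetilde K\to K$ is a surjective homomorphism, then the span $(sq,tq)$ satisfies $[\widetilde K]=|\ker q|\cdot[K]$. In particular, $[K]=0$ if $(s,t):K\to K_0\times K_1$ has infinite kernel.
\item If $\coker\delta$ is finite, then $[K']\circ[K]=[\ker\delta]$.
\item If $\coker\delta$ is infinite, then $[K']\circ[K]=0$.
\end{pnum}
\end{lemma}

\begin{proof}
(i) By the projection formula, $q_!q^*$ is multiplication by $q_!(1)$. If $\ker q$ is finite, then $q$ is a covering of degree $|\ker q|$, and $q_!(1)=|\ker q|$. Otherwise, $q_!(1)$ has negative degree and vanishes. For the second statement, apply the first to the surjection of $K$ onto its image in $K_0\times K_1$.

(ii) The differential of $\delta$ is surjective, so $t$ and $s'$ are transverse. The base change formula gives $s'^*t_!=p'_!\,p^*$, where $p$ and $p'$ are the projections from $\ker\delta$ to $K$ and $K'$. Compose with $t'_!$ on the left and with $s^*$ on the right.

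(iii) The image of $\delta$ has smaller dimension than $K_1$. So there is an element $c$ in the identity component of $K_1$ that does not lie in this image. The map $t+c$ is homotopic to $t$, and its image is disjoint from that of $s'$. Therefore $s'^*t_!=s'^*(t+c)_!=0$.
\end{proof}

\begin{lemma}\label{lemmacomponents}
If $\coker\delta$ is finite, then $\langle K'\rangle\circ\langle K\rangle=|\coker\delta|\cdot\langle\ker\delta\rangle$.
\end{lemma}

\begin{proof}
Let $N$ be the kernel of $\pi_0\delta:\pi_0K\times\pi_0K'\to\pi_0K_1$, regarded as a span of finite groups from $\pi_0K_0$ to $\pi_0K_2$. Multiplying out the definitions gives
\[ \langle K'\rangle\circ\langle K\rangle=\frac{|\pi_0K_1|\,|N|}{|\pi_0K|\,|\pi_0K'|}\,\langle N\rangle=|\coker\pi_0\delta|\cdot\langle N\rangle\ . \]
By assumption, $\delta$ maps the identity component of $K\times K'$ onto that of $K_1$. This has two consequences. First, $\coker\pi_0\delta=\coker\delta$. Second, the homomorphism $\pi_0\ker\delta\to N$ is surjective. Its fibers all have the same size, so $\langle\ker\delta\rangle=\langle N\rangle$.
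\end{proof}

\section{The equivariant field theory}

Let $G$ be a finite group that acts by holomorphic group automorphisms on a connected compact complex group $T$ with Lie algebra $\lie$. A principal $G$-bundle $P$ on a manifold $X$ gives local systems $T_P$ and $\lie_P$. Restrictions of $P$ to submanifolds will again be denoted by $P$.

For a finite cell decomposition of $X$, the cellular cochains with coefficients in $T_P$ form a complex of compact complex groups. Passing to Lie algebras is exact, so $H^j(X;T_P)$ is a compact complex group with Lie algebra $H^j(X;\lie_P)$. Its complex structure is determined by the exponential map $H^j(X;\lie_P)\to H^j(X;T_P)$. It is therefore independent of the cell decomposition, and restriction maps are holomorphic.

Let $G\text{-}\Bord$ be the symmetric monoidal category of closed surfaces with $G$-bundle and bordisms with $G$-bundle. A morphism $(W,P)$ from $(\Sigma_0,P)$ to $(\Sigma_1,P)$ gives spans
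\[ H^j(\Sigma_0;T_P)\longleftarrow H^j(W;T_P)\longrightarrow H^j(\Sigma_1;T_P)\ ,\qquad j=0,1\ . \]

\begin{definition}\label{defF}
For objects and morphisms of $G\text{-}\Bord$, we set
\begin{align*}
F(\Sigma,P)&:=H^*\big(H^1(\Sigma;T_P)\big)\otimes H^*\big(H^0(\Sigma;T_P)\big)\otimes\C\big[\pi_0H^0(\Sigma;T_P)\big]\ ,\\
F(W,P)&:=\big[H^1(W;T_P)\big]\otimes\big[H^0(W;T_P)\big]\otimes\big\langle H^0(W;T_P)\big\rangle\ .
\end{align*}
The third factor of $F(\Sigma,P)$ is even.
\end{definition}

To study gluing, let $W:\Sigma_0\to\Sigma_1$ and $W':\Sigma_1\to\Sigma_2$ be bordisms, and let $P$ be a $G$-bundle on $W''=W'\circ W$. The Mayer--Vietoris sequence with coefficients in $T_P$ reads
\begin{equation}\label{eqmv}
\begin{aligned}
0\to H^0(W'')\to H^0(W)\oplus H^0(W')&\xrightarrow{\ \delta^0\ }H^0(\Sigma_1)\\
\to H^1(W'')\to H^1(W)\oplus H^1(W')&\xrightarrow{\ \delta^1\ }H^1(\Sigma_1)\ .
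\end{aligned}
\end{equation}
The next lemma is where the dimension of the bordisms matters.

\begin{lemma}\label{lemmaduality}
If $\coker\delta^1$ is infinite, then $[H^1(W'';T_P)]=0$.
\end{lemma}

\begin{proof}
In this proof, cohomology has coefficients in $\lie_P$. A $G$-invariant real inner product on $\lie$ and the cup product give a non-degenerate real pairing on the first cohomology of any closed surface with $G$-bundle. By Poincar\'e--Lefschetz duality, the image of $H^1(W)\to H^1(\partial W)$ is its own orthogonal complement. The same holds for $W'$.

By assumption, the images of $H^1(W)$ and $H^1(W')$ do not span $H^1(\Sigma_1)$. Choose $0\neq v\in H^1(\Sigma_1)$ orthogonal to both. The class $(0,v)\in H^1(\Sigma_0)\oplus H^1(\Sigma_1)$ is orthogonal to the image of $H^1(W)$, and hence lies in this image. In other words, $v$ extends to a class on $W$ that vanishes on $\Sigma_0$. Likewise, $v$ extends to a class on $W'$ that vanishes on $\Sigma_2$.

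By Mayer--Vietoris, these two classes come from a class in $H^1(W'')$. This class vanishes on $\partial W''$, and it is non-zero because it restricts to $v$. Hence $H^1(W'';T_P)\to H^1(\partial W'';T_P)$ has a kernel of positive dimension, and Lemma~\ref{lemmapushpull}~(i) applies.
\end{proof}

\begin{proposition}\label{propequiv}
The assignment $F$ is a symmetric monoidal functor $G\text{-}\Bord\to\sVect$.
\end{proposition}

\begin{proof}
Isomorphic bordisms give isomorphic spans, and cylinders give identity spans. Disjoint unions give products, so the K\"unneth isomorphism makes $F$ compatible with the monoidal structure and the symmetry. It remains to prove
\begin{equation}\label{eqglue}
F(W',P)\circ F(W,P)=F(W'',P)\ .
\end{equation}
All maps involved are even, so the left hand side can be computed factor by factor. We omit the coefficients $T_P$ and set $c:=|\coker\delta^0|$. By~\eqref{eqmv}, we have $H^0(W'')=\ker\delta^0$, and $H^1(W'')\to\ker\delta^1$ is a surjection with kernel isomorphic to $\coker\delta^0$. Lemma~\ref{lemmapushpull}~(i) gives
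\begin{equation}\label{eqc}
[H^1(W'')]=c\cdot[\ker\delta^1]\ .
\end{equation}
There are three cases.

If $\coker\delta^0$ is infinite, then $[H^0(W')]\circ[H^0(W)]=0$ by Lemma~\ref{lemmapushpull}~(iii). Moreover, $c=0$, so $[H^1(W'')]=0$ by~\eqref{eqc}. Both sides of~\eqref{eqglue} vanish.

If $\coker\delta^1$ is infinite, then $[H^1(W')]\circ[H^1(W)]=0$ by Lemma~\ref{lemmapushpull}~(iii), and $[H^1(W'')]=0$ by Lemma~\ref{lemmaduality}. Again both sides vanish.

If both cokernels are finite, then $c\neq0$. Lemma~\ref{lemmapushpull}~(ii), equation~\eqref{eqc} and Lemma~\ref{lemmacomponents} give
\begin{align*}
[H^1(W')]\circ[H^1(W)]&=c^{-1}\,[H^1(W'')]\ ,\\
[H^0(W')]\circ[H^0(W)]&=[H^0(W'')]\ ,\\
\langle H^0(W')\rangle\circ\langle H^0(W)\rangle&=c\,\langle H^0(W'')\rangle\ .
\end{align*}
The tensor product of these three equations is~\eqref{eqglue}.
\end{proof}

\section{The Jacobian field theory}

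We now sum over all bundles. This is the orbifold construction of Schweigert and Woike \cite{sworb}, which generalizes the construction of finite gauge theories in \cite{fq}. An isomorphism $\phi$ of $G$-bundles on $\Sigma$ induces an isomorphism $\phi_*$ between the corresponding spaces $F(\Sigma,-)$. It is the value of $F$ on the mapping cylinder of $\phi$.

\begin{definition}\label{defJ}
The \emph{Jacobian field theory} $J=J_{G,T}$ assigns to a closed surface $\Sigma$ the space of all families $u=(u_P\in F(\Sigma,P))_P$ that are compatible with bundle isomorphisms. Thus
\begin{equation}\label{eqstates}
J(\Sigma)\cong\bigoplus_{[P]}F(\Sigma,P)^{\Aut P}\ .
\end{equation}
To a bordism $W:\Sigma_0\to\Sigma_1$, it assigns the map
\begin{equation}\label{eqorb}
\big(J(W)u\big)_{P_1}:=\sum_{[P,\phi]}\frac{1}{|\Aut(P,\phi)|}\ \phi_*\,F(W,P)\,u_{P|\Sigma_0}\ .
\end{equation}
The sum runs over the finitely many isomorphism classes of pairs consisting of a $G$-bundle $P$ on $W$ and an isomorphism $\phi:P|\Sigma_1\to P_1$.
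\end{definition}

\begin{proposition}\label{propJ}
The assignment $J$ is a symmetric monoidal functor $\Bord\to\sVect$. Its value on a closed three-manifold $M$ is
\begin{equation}\label{eqclosed}
J(M)=\sum_{[P]}\frac{|H^0(M;T_P)|\cdot|H^1(M;T_P)|}{|\Aut P|}\ .
\end{equation}
\end{proposition}

\begin{proof}
The first statement is the orbifold construction applied to Proposition~\ref{propequiv}. Its proof applies equally to super vector spaces, as we briefly recall. The groupoid of pairs $(P,\phi)$ on $W'\circ W$ is equivalent to the groupoid whose objects consist of a pair $(P',\phi')$ on $W'$, a bundle on $W$, and an identification of this bundle with $P'$ over $\Sigma_1$. A sum weighted by inverse orders of automorphism groups over such a groupoid can be computed by summing first over the data on $W$ and then over $(P',\phi')$. Together with~\eqref{eqglue}, this gives $J(W'\circ W)=J(W')\circ J(W)$. On a cylinder, the groupoid of pairs is equivalent to a point, so cylinders give identities. Finally, groupoids of bundles turn disjoint unions into products.

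For a span $K$ between trivial groups, $[K]=|K|$ by Lemma~\ref{lemmapushpull}~(i), and $\langle K\rangle=1$. This gives~\eqref{eqclosed}.
\end{proof}

To remove the odd states, we specialize to
\[ G=\{\pm1\}\times S_n\ ,\qquad T=E^n\ , \]
where $-1$ acts by inversion and $S_n$ permutes the factors. We write $J_n$ for the resulting theory. A $G$-bundle $P$ on $\Sigma$ consists of a double cover, with class $\alpha\in H^1(\Sigma;\Z/2)$, and an $n$-sheeted cover $\widetilde\Sigma\to\Sigma$. The local system $T_P$ is the direct image of $E_\alpha=\Z_\alpha\otimes E$ from $\widetilde\Sigma$. Since $E$ is divisible,
\begin{equation}\label{eqhom}
H^j(\Sigma;T_P)=H^j(\widetilde\Sigma;E_\alpha)=\Hom\big(H_j(\widetilde\Sigma;\Z_\alpha),E\big)\ .
\end{equation}

Let $S$ be a component of $\widetilde\Sigma$, of genus $g$. If $\alpha$ is non-trivial on $S$, then $H_0(S;\Z_\alpha)=\Z/2$ and $H_2(S;\Z_\alpha)=0$. Poincar\'e duality, the universal coefficient theorem and the Euler characteristic then give $H_1(S;\Z_\alpha)\cong\Z^{2g-2}\oplus\Z/2$. With $E[2]\cong(\Z/2)^2$ the group of 2-torsion points, we obtain
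\begin{equation}\label{eqtable}
\begin{aligned}
H^0(S;E_\alpha)&\cong E\ , & H^1(S;E_\alpha)&\cong E^{2g} &&\text{if $\alpha$ is trivial on $S$,}\\
H^0(S;E_\alpha)&\cong E[2]\ , & H^1(S;E_\alpha)&\cong E^{2g-2}\times E[2] &&\text{otherwise.}
\end{aligned}
\end{equation}

\begin{theorem}\label{thmeven}
For every $n\ge1$, all state spaces of $J_n$ are purely even. Hence $J_n$ is a topological field theory $\Bord\to\Vect$.
\end{theorem}

\begin{proof}
The central element $-1\in G$ is an automorphism of every bundle $P$. It acts by inversion on $H^0(\Sigma;T_P)$ and $H^1(\Sigma;T_P)$. By~\eqref{eqhom} and~\eqref{eqtable}, each of these groups is the product of a torus and a finite group of exponent at most two. Inversion is the identity on the finite factor, and it acts by $(-1)^i$ on the $i$-th cohomology of the torus. Therefore $-1$ acts on $F(\Sigma,P)$ as the parity operator, and the invariants in~\eqref{eqstates} are even.
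\end{proof}

\begin{remark}
Complex coefficients were chosen only for convenience. The same formulas define $J_n$ over $\mathbb{Q}$.
\end{remark}

The mapping class group representations of $J_n$ see the homology of finite covers.

\begin{lemma}\label{lemmaVV}
Let $P$ be a bundle on $\Sigma$, given by $\alpha$ and $\widetilde\Sigma$ as above, and put $V:=H_1(\widetilde\Sigma;\C_\alpha)$. Then $J_n(\Sigma)$ contains $(V\otimes V)^{\Aut P}$, compatibly with the action of all diffeomorphisms of $\Sigma$ that lift to $P$.
\end{lemma}

\begin{proof}
By~\eqref{eqhom}, the identity component of $H^1(\Sigma;T_P)$ has cohomology $\bigwedge^*(V\otimes H^1(E))\cong\bigwedge^*(V\oplus V)$. This contains $V\otimes V$ in degree two. Tensor this subspace with the class $1$ in the second factor of $F(\Sigma,P)$ and with the identity component in the third. Both of these vectors are fixed by all automorphisms. Now pass to invariants.
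\end{proof}

\begin{corollary}\label{corpa}
Let $\varphi$ be a mapping class of a closed connected oriented surface $\Sigma$ whose Nielsen--Thurston decomposition has a pseudo-Anosov piece. Then, for some $n$, the operator $J_n(\varphi)$ has an eigenvalue off the unit circle.
\end{corollary}

\begin{proof}
By Liu's theorem \cite{liu}, there is a connected finite cover $\widetilde\Sigma\to\Sigma$ and a lift $\widetilde\varphi$ of $\varphi$ that has an eigenvalue $\mu$ with $|\mu|>1$ on $V=H_1(\widetilde\Sigma;\C)$. Let $n$ be the degree of the cover and $\Gamma$ its deck group. Replacing $\varphi$ by a power, we may assume that $\widetilde\varphi$ commutes with $\Gamma$. The eigenspaces $V_\mu$ and $V_{\bar\mu}$ are complex conjugate, and hence dual, representations of $\Gamma$. So $(V_\mu\otimes V_{\bar\mu})^\Gamma$ is non-zero, and $\widetilde\varphi$ acts on it by $|\mu|^2$. Apply Lemma~\ref{lemmaVV} with $\alpha=0$.
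\end{proof}

\section{Nilpotent local operators and a one-parameter family}

Let $Z:\Bord\to\Vect$ be any topological field theory. For a connected bordism $W$ and $a\in Z(S^2)$, let $Z(W;a)$ be the map obtained by removing a ball from the interior of $W$ and inserting $a$. It does not depend on the position of the ball. Inserting $a$ and $a'$ at two places is the same as inserting $aa'$.

\begin{proposition}\label{propdeform}
Let $y\in Z(S^2)$ be nilpotent. For a connected bordism $W$ with $q$ outgoing boundary components, put
\[ Z^y(W):=Z\big(W;(1+y)^{1-q}\big)\ , \]
and for a general bordism, make this insertion in each component. Then $Z^y$ is a topological field theory. It has the same state spaces, mapping class group representations and product of local operators as $Z$.
\end{proposition}

\begin{proof}
Components with $q=1$ receive no insertion. This covers mapping cylinders and the product of local operators. Compatibility with disjoint unions is clear, so only composition needs to be checked.

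We may assume that $W''=W'\circ W$ is connected, with $q$ outgoing components. Form the graph whose $v$ vertices are the components of $W$ and $W'$, and whose $e$ edges are the components of the gluing surface. Its first Betti number is $b=e-v+1$. The exponents in $Z^y(W')\circ Z^y(W)$ add up to $v-e-q$, so
\[ Z^y(W')\circ Z^y(W)=Z\big(W'';(1+y)^{1-q-b}\big)\ . \]
For $b=0$, this is $Z^y(W'')$. For $b>0$, it suffices to prove $Z(W'';ya)=0$ for all $a\in Z(S^2)$.

In this case, some component $\Sigma$ of the gluing surface does not separate $W''$. Cutting along it gives a connected bordism $C:\Sigma_0\sqcup\Sigma\to\Sigma_2\sqcup\Sigma$. The operator $y_\Sigma:=Z(\Sigma\times[0,1];y)$ is nilpotent. Since $C$ is connected,
\[ Z(C;a)\circ(\mathrm{id}\otimes y_\Sigma)=Z(C;ya)=(\mathrm{id}\otimes y_\Sigma)\circ Z(C;a)\ . \]
Evaluating $Z(C;a)$ on a vector of $Z(\Sigma_0)$ and a covector of $Z(\Sigma_2)$ therefore gives an endomorphism $O$ of $Z(\Sigma)$ that commutes with $y_\Sigma$. The corresponding matrix coefficient of $Z(W'';ya)$ is the trace of $Oy_\Sigma$. It vanishes because $Oy_\Sigma$ is nilpotent.
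\end{proof}

\begin{theorem}\label{thmmain}
For every $\lambda\in\C$, there is a topological field theory $J^\lambda:\Bord\to\Vect$ with the following properties.
\begin{pnum}
\item Its algebra of local operators is $\C[x]/(x^2)$. In particular, $J^\lambda$ is not semisimple and does not extend to the circle.
\item For every closed connected oriented three-manifold $M$,
\[ J^\lambda(M)=\lambda\,|H_1(M;\Z)|^2+2\sum_{0\neq\alpha\in H^1(M;\Z/2)}|H_1(M;\Z_\alpha)|^2\ . \]
\item The state space of a surface of genus $g$ has dimension $224$ for $g=1$ and $2^{6g+1}$ otherwise. The Dehn twist about any essential simple closed curve acts on it with infinite order.
\end{pnum}
\end{theorem}

\begin{proof}
We work with $J_1$, so that $G=\{\pm1\}$ and $T=E$.

(i) The sphere carries only the trivial bundle. Hence $J_1(S^2)=H^0(E)\oplus H^2(E)$. Let $x\in H^2(E)$ be the class with $\int_Ex=1$. For the product bordism, the sum~\eqref{eqorb} has a single term, of weight one. The first and third factors of $F$ are trivial, and the second is given by the span $E\times E\leftarrow E\to E$ of the diagonal and the identity. So the product is the cup product, and $J_1(S^2)=\C[x]/(x^2)$. Using Proposition~\ref{propdeform}, we define
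\[ J^\lambda:=(J_1)^{2\lambda x}\ . \]
It has the same algebra of local operators. A theory that extends to the circle has a semisimple algebra of local operators by \cite{bdsv}, so $J^\lambda$ does not extend.

(ii) By definition, $J^\lambda(M)=J_1(M)+2\lambda\,J_1(M;x)$. Bundles on $M$ are classified by $\alpha\in H^1(M;\Z/2)$, and each has two automorphisms. We have $H^1(M;E_\alpha)=\Hom(H_1(M;\Z_\alpha),E)$, so
\[ |H^1(M;E_\alpha)|=|H_1(M;\Z_\alpha)|^2\ . \]
The group $H^0(M;E_\alpha)$ is $E$ for $\alpha=0$ and $E[2]$ otherwise. By~\eqref{eqclosed},
\[ J_1(M)=2\sum_{\alpha\neq0}|H_1(M;\Z_\alpha)|^2\ . \]
Removing a ball from $M$ changes neither the bundles nor $H^0$ and $H^1$. In the computation of $J_1(M;x)$, the second factor of $F$ integrates $x$ over the subgroup $H^0(M;E_\alpha)\subset E$. This gives $1$ for $\alpha=0$ and $0$ otherwise. The third factor is $1$. Thus $J_1(M;x)=\frac12|H_1(M;\Z)|^2$, and (ii) follows.

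(iii) By the proof of Theorem~\ref{thmeven}, $J_1(\Sigma_g)$ is the sum of the even parts of the spaces $F(\Sigma_g,\alpha)$. By~\eqref{eqtable}, each of these spaces has dimension $2^{4g+2}$. The even part is half of the space, except for $g=1$ and $\alpha\neq0$, where it is the whole space. This gives $32+3\cdot64=224$ for $g=1$, and $2^{2g}\cdot2^{4g+1}$ otherwise.

Let $c$ be an essential simple closed curve. If $c$ is non-separating, take $\alpha=0$. The Dehn twist then acts on $V=H_1(\Sigma_g;\C)$ by a non-trivial transvection.

If $c$ is separating, choose $\alpha$ non-trivial on both sides of $c$. The space $V=H_1(\Sigma_g;\C_\alpha)$ is the anti-invariant part of the first homology of the double cover. The curve $c$ has two lifts $\tilde c$ and $\tilde c'$. Each is non-separating, and together they bound a subsurface, so $0\neq[\tilde c]=-[\tilde c']\in V$. The Dehn twist lifts to the product of the twists about $\tilde c$ and $\tilde c'$. This acts on $V$ by the non-trivial transvection $w\mapsto w\pm2(w\cdot\tilde c)\,\tilde c$.

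In both cases the twist has infinite order on $V\otimes V=(V\otimes V)^{\{\pm1\}}$. By Lemma~\ref{lemmaVV}, it has infinite order on $J^\lambda(\Sigma_g)$.
\end{proof}

\begin{remark}
The dimensions in (iii) can be checked against (ii). For example, $J^\lambda(S^1\times S^2)=2$. For the three-torus, each of the seven non-zero classes $\alpha$ has $|H_1(-;\Z_\alpha)|=4$, which gives $2\cdot7\cdot16=224$.
\end{remark}

\begin{remark}
On a $\Z/2$-homology sphere, $J^\lambda(M)=\lambda|H_1(M;\Z)|^2$. By \cite{cks}, the Hennings invariant of the small quantum group of $\mathfrak{sl}_2$ at an odd root of unity is $|H_1(M;\Z)|$ times the $\mathrm{SO}(3)$ Reshetikhin--Turaev invariant. Tensor $J^\lambda$, for a suitable $\lambda$, with the corresponding Turaev--Viro theory. The result is a theory $\Bord\to\Vect$ whose value on every $\Z/2$-homology sphere is the squared absolute value of this Hennings invariant.
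\end{remark}

\section{Semisimplicity is detected on the sphere}

Let $Z:\Bord\to\Vect$ be any topological field theory. We write $A=Z(S^2)$ and $B=Z(S^1\times S^1)$, and we denote the Frobenius form of $B$ by $\varepsilon$. An oriented framed knot in the interior of a bordism can be \emph{labeled} by $b\in B$: we remove a tubular neighborhood $S^1\times D^2$, parametrized by the framing, and insert $b$. The following facts are immediate from the definition of the Frobenius structure on $B$.
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item A knot labeled by $1$ can be erased.
\item Two parallel copies of a knot, labeled by $b$ and $b'$, can be replaced by one copy labeled by $bb'$.
\item The value of $Z$ on $S^1\times S^2$, with the knot $S^1\times\mathrm{pt}$ labeled by $b$, is $\varepsilon(b)$.
\end{itemize}
As in the trace field theory of \cite{swtrace}, handle elements compute dimensions. If $h\in B$ is the handle element, then $\dim Z(\Sigma_g)=Z(S^1\times\Sigma_g)=\varepsilon(h^g)$. Since $B$ is finite-dimensional, there is a constant $C$ such that
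\begin{equation}\label{eqgrowth}
\dim Z(\Sigma_g)\le C^{g+1}\qquad\text{for all } g\ .
\end{equation}
The next proof plays this bound off against the growth of $m!$. The idea comes from the work of Etingof and Penneys \cite{ep} on braided categories of moderate growth.

\begin{proposition}\label{propmaschke}
If $A=\C$, then $B$ is semisimple.
\end{proposition}

\begin{proof}
Suppose that $B$ is not semisimple. The last non-zero power of its nilradical is a non-zero ideal with square zero. Since $\varepsilon$ is non-degenerate, this ideal contains an element $b$ with
\[ b^2=0\ ,\qquad\varepsilon(b)\neq0\ . \]

Let $S$ be the boundary connected sum of $m$ one-holed tori, and let $c_i$ be an oriented non-separating simple closed curve in the $i$-th torus. For every permutation $\pi\in S_m$, choose a diffeomorphism $\varphi_\pi$ of $S$ that is the identity near $\partial S$ and maps $c_i$ to $c_{\pi(i)}$, preserving orientations.

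The product $H=S\times[0,1]$ is a handlebody with $\partial H\cong\Sigma_{2m}$. Let $u\in Z(\partial H)$ be the vector given by $H$, with the knots $c_i\times\{\frac12\}$ framed by $S\times\{\frac12\}$ and labeled by $b$. Let $w$ be the covector given by an oppositely oriented copy of $H$, without knots.

A diffeomorphism $\varphi$ of $S$ that is the identity near $\partial S$ acts on $\partial H$ through $S\times\{1\}$. The number $w(Z(\varphi)u)$ is the value of $Z$ on the open book with page $S$ and monodromy $\varphi$, in which the curves $c_i$ of one page are labeled by $b$. We compute it for $\varphi=\varphi_{\pi'}^{-1}\varphi_\pi$.

If $\pi\neq\pi'$, then $\varphi(c_i)=c_j$ for some $i\neq j$. Push $c_i$ once around the open book, stopping just before it returns to its original page. It meets no other labeled knot on the way, and it becomes a parallel copy of $c_j$. Since $b^2=0$, the value is zero.

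If $\pi=\pi'$, then $\varphi$ is the identity. There are $2m-1$ disjoint arcs in $S$ that avoid the $c_i$ and cut $S$ into $m$ annuli with cores $c_i$. Each arc sweeps out a two-sphere in the open book. Cutting along these spheres and filling in balls gives $m$ copies of $S^1\times S^2$, each containing the knot $S^1\times\mathrm{pt}$ with the product framing. Since $A=\C$, we have $Z(S^3)\neq0$, and each such operation multiplies the value of $Z$ by $Z(S^3)$. So the value is $Z(S^3)^{1-2m}\,\varepsilon(b)^m\neq0$.

It follows that the vectors $Z(\varphi_\pi)u$, for $\pi\in S_m$, are linearly independent. Hence $\dim Z(\Sigma_{2m})\ge m!$ for all $m$, which contradicts~\eqref{eqgrowth}.
\end{proof}

\begin{theorem}\label{thmconverse}
For any topological field theory $Z:\Bord\to\Vect$, the algebra of local operators is semisimple if and only if the fusion algebra is semisimple. In this case, there is an integer $N\ge1$ such that the $N$-th power of every Dehn twist acts trivially on every state space.
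\end{theorem}

\begin{proof}
If $A$ is semisimple, then $Z$ is a direct sum of theories with one-dimensional algebra of local operators, by Sawin's theorem \cite{sawin}. The algebra $B$ is the product of their fusion algebras, and it is semisimple by Proposition~\ref{propmaschke}.

Conversely, the map $A\to B$, $a\mapsto Z(S^1\times D^2;a)$, is an algebra homomorphism. It is injective: gluing in a complementary solid torus with an insertion $a'$ gives $Z(S^3;aa')$, which is the non-degenerate Frobenius pairing of $A$. So $A$ has no non-zero nilpotent elements if $B$ has none.

Now let $B$ be semisimple, with primitive idempotents $e_i$. For an oriented simple closed curve $c\subset\Sigma$, labeling $c\times\{\frac12\}\subset\Sigma\times[0,1]$ defines a representation of $B$ on $Z(\Sigma)$. The mapping cylinder of the Dehn twist $\tau_c$ is obtained from $\Sigma\times[0,1]$ by a $\pm1$-surgery on this curve, with the sign fixed by orientation conventions. Hence $Z(\tau_c)$ is the action of an element $\theta=\sum_i\theta_ie_i\in B$ that is independent of $\Sigma$ and $c$. It remains to show that each $\theta_i$ is a root of unity. For this we use a version of Vafa's determinant argument \cite{vafa}.

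Take a non-separating curve $c$ in $\Sigma_4$. Then $e_i$ acts non-trivially on $Z(\Sigma_4)$. Indeed, we may precompose its action with three 1-handles and postcompose with three canceling 2-handles, all attached away from $c$. The result is multiplication by $e_i$ on $B$. So the eigenspace $U$ of $Z(\tau_c)$ for the eigenvalue $\theta_i$ is non-zero.

Cutting $\Sigma_4$ along $c$ gives a surface of genus three with two boundary circles. Its mapping class group relative to the boundary is perfect \cite{korkmaz}. This group acts on $Z(\Sigma_4)$, commutes with $Z(\tau_c)$, and contains a boundary twist that acts as $Z(\tau_c)$. It therefore acts on $U$ with determinant one, and $\theta_i^{\dim U}=1$.
\end{proof}

\end{document}
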